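# Smooth Schubert varieties in Kac–Moody flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the smooth Schubert varieties in the flag variety of an arbitrary Kac–Moody group. They are iterated fibre bundles built from longest elements and one explicit further family, and each flag variety contains only finitely many. We determine exactly when the Ryan–Wolper theorem holds. It holds for all symmetric Cartan matrices and in all affine types except $A_{2r}^{(2)}$, $r\ge2$, where it fails. Whenever it holds, smooth Schubert varieties are in bijection with explicitly labelled staircase diagrams.

## 1. Introduction

Let $G$ be the complex Kac–Moody group of a generalized Cartan matrix, not necessarily symmetrizable, with Weyl group $(W,S)$. We call elements of $S$ *letters*. Write $X(w)\subset G/B$ for a Schubert variety and $X^J(w)$ for its image in $G/P_J$. Write $S(w)$, $D_L(w)$, $D_R(w)$ for the support and descent sets of $w$, and $u_J$ for the longest element of a finite $W_J$.

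### Previous results

Ryan and Wolper [Ry, Wo] proved that smooth Schubert varieties of type $A$ are iterated fibre bundles of Grassmannians. Richmond and Slofstra extended this to finite type [RS16], building on type-by-type and partly computational results [BP, OY]. They then encoded the bundles by staircase diagrams [RS17].

Beyond finite type, classifications were known in these cases:

- affine type $A$ [BC, RS18];
- affine Grassmannians [BM];
- closures of special parahoric orbits in twisted affine Grassmannians [HR];
- Coxeter groups avoiding certain triangle groups [RS14].

Richmond and Slofstra conjectured that the bundle structure exists for rationally smooth elements of every Coxeter group (see also [OR]). Gaetz and Gao [GG] disproved this in the Weyl group $\widetilde C_2$. To our knowledge, the smooth Schubert varieties had not been classified even in the affine flag varieties of types $\widetilde B,\widetilde C,\widetilde D,\widetilde E$.

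### New results

**Definition.** A *block* is an element of one of the following two kinds.

1. The element $u_I$, for $I\subset S$ connected and of finite type.
2. The element $c\,s_0\,u_J$ or its inverse. Here $s_0,s_1,\dots,s_r$ ($r\geq1$) is an induced path in the Dynkin diagram with $\langle\alpha_{i-1},\alpha_i^\vee\rangle=-1$ for all $i$, the set $J=\{s_1,\dots,s_r\}$ is of finite type, and either
   - (type I) $c=s_r\cdots s_1$, or
   - (type II) $J$ has type $C_r$, with $\alpha_r$ its only long simple root, and $c=s_j\cdots s_{r-1}s_rs_{r-1}\cdots s_1$ for some $1\le j<r$.

A block is *exceptional* if it is not of the first kind.

In a rank two Weyl group with generators $s,t$, call $d$ *admissible* if $\ell(d)\le2$, or $d$ is the longest element, or $d=sts$ with $\langle\alpha_t,\alpha_s^\vee\rangle=-1$. Call $w\in W$ *good* if every coset of every maximal dihedral reflection subgroup meets $[e,w]$ either in the empty set or in an interval $[e,d]$ with $d$ admissible. Here a coset is identified with the subgroup through its minimal element.

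**Theorem A.** *For any $G$ and any $w\in W$, the following are equivalent.*

1. *$X(w)$ is smooth.*
2. *$w$ is good.*
3. *Either $w=e$, or $w=pb$, where $p$ is a block, $K=S(p)\cap S(b)$ is a proper subset of $S(p)$ contained in $D_R(p)$, $b$ has no left descent in $K$, and $u_Kb$ again satisfies (3).*

*In (3), $X(w)$ is a Zariski-locally trivial bundle over $X^K(p)$ with fibre $X(u_Kb)$.*

Taking preimages in $G/B$, this also classifies the smooth Schubert varieties in $G/P_J$ whenever $W_J$ is finite. That includes every affine partial flag variety.

**Corollary B.** *Every $G/B$ contains only finitely many smooth Schubert varieties. If $J=S\setminus\{s\}$ is of finite type and $v\in W^J$ has full support, then $X^J(v)$ is smooth if and only if $vu_J$ is a block.*

Call $G$ *wild* if it has a path as in the definition with $\langle\alpha_1,\alpha_0^\vee\rangle\le-2$ and $J$ not simply laced. Otherwise call it *tame*. All finite types and all symmetric Cartan matrices are tame. The only wild affine types are $A_{2r}^{(2)}$, $r\ge2$.

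A parabolic decomposition $w=vu$, with $v\in W^J$ and $u\in W_J$, is *Billey–Postnikov* (BP) if $S(v)\cap J\subset D_L(u)$. It is *Grassmannian* if $|S(w)\setminus J|=1$.

**Corollary C.** *If $G$ is tame and $W_J$ is finite, every smooth Schubert variety in $G/P_J$ is an iterated fibre bundle of smooth Schubert varieties of Picard rank one. If $G$ is wild, there is a smooth $X(w)$ such that $w\neq e$ has no Grassmannian BP decomposition.*

**Corollary D.** *If $G$ is tame, the map $\Lambda$ of [RS17] is a bijection from staircase diagrams with a labelling by blocks to smooth Schubert varieties in $G/B$. If the Cartan matrix is symmetric, smooth Schubert varieties are in bijection with spherical staircase diagrams.*

No computer calculation and no previous classification of smooth Schubert varieties is used. We do not treat rational smoothness, or $G/P_J$ with $W_J$ infinite.

The proof expands the inversions of $w$ in the basis given by the Schubert divisors of $X(w)$ (§3). A count of invariant curves splits off one factor at a time (§4). Sections 5 and 6 show that the factors which cannot be split are blocks. Restriction to root subsystems comes from [BP, BB], and the comparison of tangent weights along invariant curves from [Ca, CK].

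## 2. Rank two

Let $\Psi$ be the set of real coroots. For $\theta\in\Psi$, let $r_\theta$ be its reflection and $\theta^\vee$ its root. The *inversions* of $w$ are the elements of $N(w)=\{\theta\in\Psi^+:w\theta<0\}$. They span the coroot lattice of $S(w)$ over $\mathbb Z$. We use four standard facts.

**(S1) Flattening** [Dy90, Dy91, MP]. Let $V$ be a subspace spanned by coroots. The group $W_V$ generated by the reflections of $\Psi\cap V$ is the Weyl group of a generalized Cartan matrix. Its real coroots map linearly and bijectively to $\Psi\cap V$, preserving signs and pairings. A coset $xW_V$ has a unique minimal element $x_0$, and $d\mapsto x_0d$ is an isomorphism of directed Bruhat graphs. If $w=x_0w_V$, then $N(w_V)=N(w)\cap V$.

The maximal dihedral reflection subgroups are the $W_P$ with $P$ a plane. Hence planes, and relations $\mu+\nu=\theta$, are the same for $W_V$ as for $W$. We always work in the parabolic subgroup on the support of the element under study, with linearly independent simple coroots.

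**(S2)** [Ca; Ku, Ch. XII]. The torus-invariant curves of $X(w)$ are the edges of the Bruhat graph of $[e,w]$. This graph is regular if and only if $[e,w]$ is rank-symmetric. It is regular if $X(w)$ is smooth.

**(S3)** [RS16, Thm. 3.3, Prop. 4.2]. If $w=vu$ is BP with respect to $J$, then $X(w)\to X^J(v)$ is Zariski-locally trivial with fibre $X(u)$. The same holds for $X^K(w)\to X^J(v)$, with fibre $X^K(u)$, when $K\subset D_R(u)$.

**(S4)** $X(w)$ is smooth if and only if $X(w^{-1})$ is. Indeed, smoothness can be tested at the base point, and inversion identifies the neighbourhoods $\overline{BwB}\cap U^-$ and $\overline{Bw^{-1}B}\cap U^-$.

**Lemma 2.1.** *If $p$ is a block, then $X(p)$ is smooth.*

*Proof.* By (S3) and (S4), it suffices to treat $X^J(cs_0)$. Its Schubert subvarieties form a chain. Applying the letters of $cs_0$ successively to the fundamental weight $\omega_{s_0}$ subtracts one simple root at each step. By Chevalley's formula, the corresponding ample, globally generated line bundle has degree one. So $X^J(cs_0)$ is a projective space. ∎

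In particular, admissible elements are smooth.

**Lemma 2.2.** *If $X(w)$ is smooth, then $w$ is good.*

*Proof.* The tangent weights at $x\le w$ are the roots of the edges at $x$, taken with sign $+$ for downward edges and $-$ for upward edges. Along an edge with root $\beta$, the multisets of weights at the two ends agree modulo $\beta$. So for a maximal dihedral subgroup $D$, the graph on $Dx\cap[e,w]$ is regular.

This set is a lower ideal of $D$. If it had two maximal elements, of length $m$, then an element of length $m-1$ would have degree $m+1$. So it is an interval $[e,d]$.

Suppose $d=sts\cdots$ has length $m\ge3$ and is not longest. Let $\alpha,\beta$ be the roots of $s,t$, and put $\gamma_1=\alpha$, $\gamma_2=s\beta$, $\gamma_3=st\alpha$, and so on. Consider the edge from $sd$ to $tsd$, which has root $\beta$. The other downward edges at its two ends match modulo $\beta$. The remaining upward edges have roots $\alpha$ and $\gamma_{m-1}$. So $\gamma_{m-1}$ has $\alpha$-coefficient $1$.

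For $m=3$ this is admissibility. For $m\ge4$ it happens only in type $G_2$, with $\alpha$ long and $m=5$. In that case the root $2\alpha+3\beta$ occurs at $e$, but no root with $\alpha$-coefficient $2$ occurs at $t$, a contradiction. ∎

**Lemma 2.3.** *Let $w$ be good. Then $w^{-1}$ is good, and the Bruhat graph of $[e,w]$ is regular. Each nonempty set $\{d\in W_V:x_0d\le w\}$ is a lower interval whose maximum is good. In particular, $w_V$ is good.*

*Proof.* The definition of goodness is invariant under inversion. Given an edge, sort the other edges at its two ends by the dihedral coset they span with it. Dihedral intervals are regular, so the two ends have the same degree.

Any two upward edges at a point of $x_0W_V\cap[e,w]$ have a common upper bound in their dihedral coset. The diamond lemma therefore gives a unique maximum. It is good by (S1). ∎

## 3. The inversion cone

In this section $w$ is good, $S(w)=S$, $n=|S|$ and $N=N(w)$. If a plane $P$ contains at least two inversions, then $N\cap P$ has one of three forms:

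- *full*: it is all of $\Psi^+\cap P$, of finite type;
- a *pair* $\{\mu,\nu\}$, with $\langle\nu,\mu^\vee\rangle>0$;
- a *fake triple* $\{\mu,\mu+\nu,\nu\}$, with $\langle\nu,\mu^\vee\rangle=\langle\mu,\nu^\vee\rangle=\kappa-2\ge0$.

The last comes from $sts$ with $\kappa=-\langle\alpha_s,\alpha_t^\vee\rangle\geq 2$, where $\mu=\alpha_s^\vee$ and $\nu=\alpha_t^\vee+(\kappa-1)\alpha_s^\vee$. In the last two cases exactly one of the two extreme elements is simple in $P$. In all cases, each non-extreme element is a sum of two others.

### Vertices

A *vertex* is an inversion that is not a sum of two inversions. Equivalently, it is extreme in every plane. For any element of $W$ and any inversion $\theta$ of it, counting inversions plane by plane gives
$$\ell(w)-\ell(wr_\theta)-1=\sum_{P\ni\theta}\big(\ell(w_P)-\ell(w_Pr_\theta)-1\big).$$
So $\theta$ is extreme in every plane exactly when $w$ covers $wr_\theta$.

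By (S2) there are $n$ vertices. They generate $N$ additively, so they form a $\mathbb Z$-basis of the coroot lattice. From now on, *coefficients*, the *support* $\operatorname{supp}\theta$ and the *height* $h(\theta)$ of an inversion refer to this basis. Write $x^*$ for the coefficient function of the vertex $x$. Let $\Gamma$ be the graph on the vertices in which $x$ and $z$ are *joined* when $x+z\in N$.

A *face* is a set $F$ of vertices. By flattening, the inversions supported in $F$ are those of a good element $w_F$ with vertex set $F$. A *defect* is a pair of vertices whose plane is not full.

Every root of the dual Kac–Moody algebra that lies in the cone spanned by $N$ belongs to $N$. So the root spaces of $N$ span a Lie algebra, and their brackets are nonzero whenever the sum is a root. This algebra is generated by the root spaces of the vertices. Hence supports are connected in $\Gamma$, and the Jacobi identity gives:

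**(J)** If $\mu,\nu_1,\nu_2,\nu_1+\nu_2$ and $\mu+\nu_1+\nu_2$ lie in $N$, then $\mu+\nu_1$ or $\mu+\nu_2$ lies in $N$.

By (J) and induction on $h(\nu)$, if $\theta=\mu+\nu$ in $N$, then $\theta$ is reached from $\mu$ within $N$ by adding one vertex at a time. It follows that $\theta$ is reached in this way from any vertex of its support.

Call a vertex $x$ *removable* from $\theta$ if $\theta-x\in N$. For a set $M$ of at least two vertices, call $\theta$ *$M$-minimal* if its support contains $M$ and no removal preserves this property. The removable vertices of such a $\theta$ lie in $M$ and have coefficient one. There are at least two of them, by the previous paragraph. If $\Gamma$ is a tree, they are leaves of $\operatorname{supp}\theta$.

**Lemma 3.1.** *Let $h_P$ denote height with respect to the extreme elements of $N\cap P$. For $\theta\in N$,*
$$h(\theta)-1=\sum_{P\ni\theta}\big(h_P(\theta)-1\big).$$
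*In particular, $\theta$ is non-extreme in at most $h(\theta)-1$ planes.*

*Proof.* Let $U(x)$ be the sum of the roots of the upward edges at $x\le w$. For a smooth Schubert variety the tangent weights at $x$ sum to $\rho-x\rho-U(x)$, so $U$ changes along an edge by a multiple of its root. Summing over dihedral cosets gives the same conclusion for every good $w$.

Choose a weight $\chi$ such that $U(x)-x\chi$ is constant on $\{e\}\cup S$. It is then constant on $[e,w]$, because every other element has two downward edges with independent roots. Thus $U(x)=x\chi-w\chi$, and
$$U(wr_\theta)=\chi(\theta)\,(-w\theta^\vee).$$
If $\theta$ is a vertex, then $wr_\theta$ has only one upward edge. Hence $\chi=h$ on coroots. Now sort the upward edges at $wr_\theta$ by dihedral coset, and apply the same formula in each coset. ∎

### First and last vertices

Call a vertex $\lambda$ *last* if $\lambda^*\ge0$ on $\Psi^+$. Then $\lambda^*$ is dominant and vanishes on $n-1$ independent positive coroots, so $\lambda^*=\omega_s$ for some letter $s$. Write $w=vu$ for the parabolic decomposition with respect to $S\setminus\{s\}$. The inversions involving $\lambda$ form the set $u^{-1}N(v)$. Conversely, if $S(u)=S\setminus\{s\}$, then exactly one vertex lies outside $N(u)$, and it is last.

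The map $\theta\mapsto-w\theta$ identifies $N(w)$ with $N(w^{-1})$. Call a vertex *first* if it is last for $w^{-1}$. A coroot with positive coefficient at a first vertex is made negative by $w$.

**Lemma 3.2.** *If $w\ne u_S$, some vertex lying in a defect is last but not first. Consequently, the inversions of a face without defects form a finite positive system, with the vertices as its base.*

We call a face without defects *full*.

*Proof.* Order the letters by their first occurrence in a reduced word read from the right. Successive parabolic decompositions show that the basis of vertices is unitriangular in the simple coroots. Since $D_R(w)\neq S$, some vertex is not simple. The latest such vertex $\lambda$ is last, say $\lambda^*=\omega_s$. It is not first, because $\alpha_s^\vee\notin N$.

There is a plane in which $\lambda$ is not simple. That plane carries a pair or a fake triple. Let $\gamma$ be its other extreme element. Then $\lambda=\varepsilon+m\gamma$ with $m\ge1$ and $\varepsilon\in\Psi^+$. So $\gamma$ does not involve $\lambda$, since otherwise $\gamma-\lambda$ would be a nonnegative combination of positive coroots.

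Suppose $\lambda$ lies in no defect. Then it pairs nonpositively with every other vertex, and negatively with those joined to it. Since $\langle\gamma,\lambda^\vee\rangle\ge0$, this pairing is zero and $\lambda$ is not joined to $\operatorname{supp}\gamma$. The plane then carries a fake triple, and $\gamma+\lambda\in N$ has disconnected support, a contradiction. ∎

Let $v_s$ be the minimal element of $wW_{S\setminus\{s\}}$. Call $w$ *primitive* if $S(v_s)=S$ for every $s$. Equivalently, $w$ lies in no product $W_IW_J$ of proper parabolic subgroups, so the condition is invariant under inversion.

Call a vertex *universal* if, for each other vertex, some inversion involves both. Equivalently, the inversions involving it span the whole space. So the first and last vertices of a primitive element are universal.

If some inversion has full support, then $w$ is primitive. Indeed, all vertices are then universal, and for each $s$ the inversions on which $\omega_s$ is positive include all those involving a suitable vertex.

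**Lemma 3.3.** *If some last vertex is universal, then the Dynkin diagram and $\Gamma$ are trees.*

*Proof.* Use $\lambda,s,v,u$ as above, and put $\beta=u\lambda$. The element $u$ makes all other vertices negative, so every element of $N(v)$ is bounded above by a multiple of $\beta$. Hence $\beta$ involves every simple coroot, and its $\alpha_s^\vee$-coefficient is $1$.

The diagram $S=S(v)$ is connected, so $\eta=\sum_{t\in S}\alpha_t^\vee$ is a root of the dual algebra. Since $v\eta\le v\beta<0$, it is real. So $\langle\alpha_t,\eta\rangle>0$ for some $t$. If $n>1$, this $t$ is a leaf and $t\eta=\eta-\alpha_t^\vee$. By induction the diagram is a tree.

It follows that $[e,w]$ has at most $\binom n2+n-1$ elements of length two. We now count those of length $\ell(w)-2$.

Fix a vertex $i$. In each plane $P\ni i$, the set $N(wr_i)\cap P$ is $(N\cap P)\setminus\{i\}$ or its image under $r_i$. So $z^*\ge0$ on $N(wr_i)$ for every vertex $z\ne i$. Therefore, for each vertex $j\ne i$, the extreme elements of $N(wr_i)\cap\operatorname{span}(i,j)$ are extreme in every plane, and give lower covers of $wr_i$. There is at least one such element, and there are two if $j$ is joined to $i$.

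Bruhat intervals of length two are diamonds. So there are at least $\binom n2+|E(\Gamma)|$ elements of length $\ell(w)-2$. By (S2), $|E(\Gamma)|\le n-1$. Finally, $\Gamma$ is connected because $\lambda$ is universal. ∎

When the diagram is a tree, the coroots carry an invariant form. Put $q(\theta)=(\theta,\theta)>0$. The list of plane sections gives the following rules for distinct $\mu,\nu\in N$.

- **(R1)** If $(\mu,\nu)<0$, then $(\mu,\nu)=-\frac12\max(q(\mu),q(\nu))$ and $\mu+\nu\in N$.
- **(R2)** Suppose $\mu+\nu\in N$. If $q(\mu)>q(\nu)$, then $(\mu,\nu)<0$, $q(\mu)/q(\nu)\in\{2,3\}$, $q(\mu+\nu)=q(\nu)$ and $\mu+2\nu\in N$. If $q(\mu)=q(\nu)$, then $q(\mu+\nu)\ge q(\mu)$.
- **(R3)** If neither support contains the other, then $\mu,\nu$ are extreme in their plane, so $\frac12(\mu+\nu)\notin N$.

## 4. Splitting

For $I,J\subset S$, we use the standard reduced factorization
$$w=a\,y\,k\,b.\tag{1}$$
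Here $y$ is minimal in $W_IwW_J$, $K=J\cap y^{-1}Iy$, and $k\in W_K$. The element $a\in W_I$ is minimal in $aW_{yKy^{-1}}$, and $b\in W_J$ is minimal in $W_Kb$.

Put $f(\theta)=\sum_{s\notin J}\omega_s(\theta)$ and $g(\theta)=-\sum_{s\notin I}\omega_s(w\theta)$. The four factors partition $N$ into the sets
$$N_+=(ykb)^{-1}N(a)=\{f>0=g\},\qquad R=(kb)^{-1}N(y)=\{f,g>0\},$$
$$N_0=b^{-1}N(k)=\{f=g=0\},\qquad N_-=N(b)=\{g>0=f\}.$$

**Lemma 4.1.** *Let $w$ be good. Let $i,j\in N_0$ be vertices, each of which occurs both in an element of $N_+$ and in an element of $N_-$. Then $\{i,j\}$ is not a defect.*

*Proof.* Suppose it is a defect, with $i$ simple in its plane. Adding one vertex at a time, we find $\nu,\nu+i\in N_+$ and $\mu,\mu+j\in N_-$.

Flatten to $\operatorname{span}(i,j,\mu,\nu)$. The forms $f$ and $-g\circ w^{-1}$ remain dominant for the flattened element. They therefore give a factorization (1) of it, with the induced partition. So we may assume that $|K|=2$, and that $k$ has length $2$ or $3$ and is not longest.

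The coroot $bj$ is a nonsimple coroot of $W_K$, and it lies in the span of $S(b)$ because $j$ does. Thus $K\subset S(b)$. Similarly, $-kbi$ is nonsimple and $ykbi$ lies in the span of $S(a)$. Thus $yKy^{-1}\subset S(a)$.

Let $\bar a,\bar b\in W_K$ be maximal with $y\bar ay^{-1}\le a$ and $\bar b\le b$. Both have support $K$. Write $*$ for the Demazure product. By the subword property, the maxima of $[e,w]$ in $yW_J$, in $W_Iy$, and in their intersection $yW_K$ are respectively
$$y(\bar a*k)b,\qquad ay(k*\bar b),\qquad y(\bar a*k*\bar b).$$
The upward edges at $y$ in these two cosets number at most $\ell(w)-\ell(y)$. By Lemma 2.3, this says
$$\ell(\bar a*k)+\ell(k*\bar b)\le\ell(k)+\ell(\bar a*k*\bar b).$$

Both $\bar a*k$ and $k*\bar b$ are longer than $k$, so the inequality shows that neither is longest. Both are admissible, by Lemma 2.3. So $k=st$, and the two products are $tst$ and $sts$. These are both admissible only in type $A_2$, where they are longest. This is a contradiction. ∎

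We also need an elementary fact (compare [RS17, Lemma 3.8]).

**(D)** Let $p\in W_I$, let $b$ be minimal in $W_Ib$, and let $t\in D_R(pb)\setminus S(b)$. Then $t$ commutes with $S(b)$, and $t\in D_R(p)$.

Indeed, $b\alpha_t$ is a positive root of $W_I$. It is simple because $b^{-1}$ keeps all such roots positive. Hence $b\alpha_t=\alpha_t$, which gives both claims.

**Proposition 4.2.** *Every good $w\neq e$ is a product $pb$ with the following properties. The element $p$ is good and primitive on its support $I$, and $b$ is minimal in $W_Ib$. The set $K=I\cap S(b)$ is a proper subset of $I$ contained in $D_R(p)$, and $u_Kb$ is good.*

*Proof.* Assume $S(w)=S$. Choose $s$ so that $I=S(v_s)$ is minimal under inclusion. The set $I$ is connected. Write $w=pb$ with $p\in W_I$ and $b$ minimal in $W_Ib$. Then $J=S(b)$ does not contain $s$.

In (1) we have $y=e$ and $p=ak$. Also $S(a)=I$, because $a\ge v_s$. The faces $\{g=0\}$ and $\{f=0\}$ have $|I|$ and $|J|$ vertices, and they are spanned by $N_+$ and $N_-$ respectively. Together they contain all vertices, since $R=\emptyset$.

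So $N_0$ has $|K|$ vertices. By Lemma 4.1 it has no defect. Hence $k=u_K$. The elements $p$ and $u_Kb$ are good by Lemma 2.3.

Suppose $p$ is not primitive. The same construction gives $p=p'b'$ with $S(p')\subsetneq I$ and $\emptyset\ne S(b')\subsetneq I$. Choose $t\in I\setminus S(b')$ adjacent to $S(b')$. By (D), $t\notin D_R(p)$, so $t\notin J$. Then $S(v_t)\subset S(p')$, contrary to the choice of $I$. ∎

## 5. Exceptional blocks

The core of the paper is the following statement.

**Theorem 5.1.** *Every primitive good element is a block.*

We prove it in this section and the next, by induction on length, for all generalized Cartan matrices at once.

### The inversions of an exceptional block

For $w=cs_0u_J$, put $x_i=-u_J\alpha_i^\vee$ for $1\le i\le r$, and $\gamma=u_J\alpha_0^\vee$. Then $N$ consists of the positive coroots of $J$ and the elements $\gamma-\nu$. Here $\nu$ runs through the partial sums, including $0$, of the sequence
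$$x_1,\dots,x_r\quad\text{(type I)},\qquad x_1,\dots,x_r,x_r,\dots,x_{j+1}\quad\text{(type II)}.$$
Let $\sigma$ be the final element $\gamma-\nu$. The vertices are $\sigma,x_1,\dots,x_r$.

In type I, $\Gamma$ is the path $\sigma,x_r,\dots,x_1$, and $\gamma$ is the sum of all vertices. In type II, the $x_i$ form a diagram of type $B_r$ with $x_r$ short, the vertex $\sigma$ is joined to $x_{j+1}$, and
$$\gamma=\sigma+(x_1+\dots+x_j)+2(x_{j+1}+\dots+x_r).$$
In type II we call $\{x_{j+1},\dots,x_r\}$ the *arm*. In both types we call $\sigma$ and $\tau=x_1$ the *ends*. They are the leaves of $\Gamma$ with coefficient one in $\gamma$. Put $\kappa=q(\gamma)/q(x_1)$.

The following facts can be read from this list. They apply equally to $w^{-1}$.

- **(E1)** The only inversion of full support is $\gamma$. We have $(\gamma,\sigma)=(\gamma,\tau)=q(\gamma)/2$, and $\gamma$ is orthogonal to the other vertices.
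- **(E2)** We have $q(\gamma)\ge q(x_1)\ge\dots\ge q(x_r)$ and $q(\gamma)\ge2q(x_r)$. Also $q(\sigma)=q(x_r)$ in type I, and $q(\sigma)=q(x_1)$ in type II.
- **(E3)** In each decomposition $\gamma=\mu+\nu$ in $N$, each summand involves exactly one end, and $q(\mu)=q(\nu)$. The decomposition is a fake triple when $q(\nu)<q(\gamma)$. This holds for $\nu=x_1+\dots+x_r$.
- **(E4)** The defects are: $\{\sigma,\tau\}$ if $\kappa>1$; $\{\sigma,x_i\}$ in type I if $q(x_i)<q(x_{i-1})$; and $\{\sigma,x_j\}$ in type II.
- **(E5)** If the complement of $\tau$ is full, the whole description is symmetric in $\sigma$ and $\tau$. Otherwise that complement is exceptional, with top inversion $\gamma-\tau$ and ends $\sigma,x_2$.

### A letter that occurs once

**Proposition 5.2.** *Let $w$ be good with support $S$, where $|S|\ge2$, and assume Theorem 5.1 for shorter elements. Suppose $w\in W_JsW_J$ with $J=S\setminus\{s\}$. Suppose also that the minimal elements of $wW_J$ and $W_Jw$ have full support. Then $w$ is a block.*

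*Proof.* Write $w=askb$ as in (1). Then $S(a)=S(b)=J$, and $K$ consists of the letters of $J$ that commute with $s$.

The faces $\{f=0\}$ and $\{g=0\}$ are distinct, have $n-1$ vertices each, and are spanned by $N_-$ and $N_+$. So Lemma 3.3 applies, and $N_0$ has $n-2$ vertices. Hence the diagram is a tree, $s$ is a leaf with neighbour $s_1$, and $K=J\setminus\{s_1\}$. By Lemma 4.1, $k=u_K$.

*A chain.* The maximum of $[e,w]\cap W_J$ is $m=a*(kb)$, which is good. A reflection in $W_JsW_J$ sends $\omega_s$ to some $\omega_s-d\alpha_s$ with $d\in W_J$, so its root is $d\alpha_s$. Therefore the reflections below $w$ and outside $W_J$ are the elements $dsd^{-1}$ with $d$ in
$$\mathcal C=\{d\in W_J\cap W^K: d\le a,\ d\le b^{-1}\}.$$
Regularity gives $|\mathcal C|=\ell(w)-\ell(m)=\delta+1$, where $\delta=\ell(a)+\ell(kb)-\ell(m)$.

The surjection $\overline{BaP_K}\times^{P_K}X(kb)\to X(m)$ has fibres of dimension at least $\delta$. Its fibre over the base point is $X^K(a)\cap X^K(b^{-1})$. So $\mathcal C$ contains an element of length at least $\delta$. It follows that $\mathcal C$ is a chain, with a maximum $c$ of length $\delta$.

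Both $a$ and $b^{-1}$ have support $J$ and unique right descent $s_1$. So both lie above the product along any path in $J$ ending at $s_1$. These products lie in $\mathcal C$. Hence $J$ is a path $s_1,\dots,s_r$, and $c\ge s_r\cdots s_1$.

*The Cartan entries.* Let $d<td$ be consecutive in $\mathcal C$, with $t\in J$. Exactly three reflections below $w$ have roots in the plane of $\alpha_t$ and $d\alpha_s$. Indeed, those other than $t$ have roots of equal length on the line $d\alpha_s+\mathbb R\alpha_t$. Admissibility gives
$$\langle d\alpha_s,\alpha_t^\vee\rangle=-1.\tag{2}$$
With $s_0=s$, this yields $\langle\alpha_{i-1},\alpha_i^\vee\rangle=-1$ for all $i$.

*One of $a,b^{-1}$ equals $c$.* Every element of $W_J\cap W^K$ other than $e$ and the paths $s_i\cdots s_1$ lies above some $p_l=s_{l-1}s_ls_{l-1}\cdots s_1$, where $s_{l-1}s_l$ is a multiple edge of $J$. If $p_l\in\mathcal C$, then $l=r$ because $\mathcal C$ is a chain, and (2) shows that this edge is double.

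The element $m$ lies above all paths in $J$. So it is primitive, and hence a block by induction. If $J$ has more than one multiple edge, then $m$ is exceptional. By the direction of the edges, there are then exactly two multiple edges, one of them is $s_1s_2$, and $m\in W_Ks_1W_K$. Thus in every case at most one $p_l$ lies below $m$.

Suppose that $a>c$ and $b^{-1}>c$. Both then lie above that one $p_l$, so $l=r$ and the last edge is double. Either $J$ has type $C_r$, or $K$ has type $C_{r-1}$ and $m\in W_Ks_1W_K$. In both cases $[e,m]\cap W^K$ is a chain. So $a$ and $b^{-1}$ are comparable, and the smaller one lies in $\mathcal C$, a contradiction.

After inverting $w$ if necessary, we have $a=c$. Then $\delta=\ell(a)$, so $a*(kb)=kb$, and therefore $kb=u_J$. Finally, if $c$ is not the path $s_r\cdots s_1$, then $p_r\in\mathcal C$, so $J$ has type $C_r$ and $c$ is of type II. ∎

For a last vertex $\lambda$, with $\lambda^*=\omega_s$ and $w=vu$ as in §3, put $\theta_\lambda=u^{-1}\alpha_s^\vee\in N$.

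**Lemma 5.3.** *If $\langle\lambda,\theta_\lambda^\vee\rangle>0$, then $w\in W_JsW_J$, where $J=S\setminus\{s\}$.*

*Proof.* For every other vertex $z$, the coroot $uz$ is a negative coroot of $J$, so $\langle z,\theta_\lambda^\vee\rangle\ge0$. Hence $\langle\alpha_s,\eta\rangle\ge\omega_s(\eta)$ for all $\eta\in N(v)$. So $\omega_s$ vanishes on $N(vs)=s\big(N(v)\setminus\{\alpha_s^\vee\}\big)$, which means that $vs\in W_J$. ∎

## 6. Proof of Theorem 5.1

Let $w$ be primitive, good and not longest. By Lemma 3.3, $\Gamma$ is a tree and (R1)–(R3) apply. By Proposition 5.2, it suffices to verify the hypothesis of Lemma 5.3 for $w$ or for $w^{-1}$.

By induction, a proper face that is the support of an inversion is either full or exceptional. For an exceptional face $F$ we use the notation of §5, writing $\gamma_F$ for $\gamma$ when necessary. In particular:

**(M)** If the sum of the vertices of a proper face is an inversion, then either $q$ is constant on the face, or the face is a path along which $q$ is monotone.

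Lemma 3.2, applied to $w$ and $w^{-1}$, gives a last vertex $\lambda$ and a first vertex $\varphi\neq\lambda$, each lying in a defect. Use (1) with $f=\lambda^*$ and $g=\varphi^*$. The set $R$ contains $\theta_\lambda$, and it consists of *all* coroots with positive coefficients at both $\lambda$ and $\varphi$. Therefore:

**(I)** The set $R$ is stable under $r_\mu$ whenever $\mu$ involves neither $\lambda$ nor $\varphi$.

### 6.1. Extending an exceptional face

**Lemma 6.1.** *Let $F$ be an exceptional face.*

*(a) If $x\notin F$ is a vertex and $\gamma+x\in N$, then $q(x)\ge q(\gamma)$.*

*(b) There are no vertices $x,x'\notin F$, joined to $\sigma$ and $\tau$ respectively, with $\gamma+x\in N$ and $\gamma+x'\in N$.*

*Proof.* Take a fake triple $\gamma=\mu+\nu$, where $\mu$ involves $\sigma$ and $\nu$ involves $\tau$.

(a) In the flattening to $\operatorname{span}(\mu,\nu,x)$, the elements $\mu,\nu,x$ are vertices, since $\sigma^*,\tau^*,x^*$ is the dual basis. So $\gamma+x$ has height three there. By Lemma 3.1, $\mu+x$ and $\nu+x$ are not both in $N$. Say $\nu+x\notin N$, so that $(\nu,x)\ge0$. If $q(x)<q(\gamma)$, then
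$$-\tfrac12q(\gamma)=(\gamma,x)\ge(\mu,x)\ge-\tfrac12\max(q(\mu),q(x)),$$
which is false.

(b) Since $\Gamma$ is a tree, $x\neq x'$, and $x$ is not joined to $\operatorname{supp}\nu$. So (J) gives $\mu+x\in N$. By (a) and (R2), $x+2\mu\in N$ and $q(\gamma)\le3q(\mu)$. This inequality shows that $\varepsilon=\mu-\nu$ is a real coroot. Similarly, $x'+2\nu\in N$.

Flatten to $\operatorname{span}(\varepsilon,\gamma+x,\gamma+x')$. The planes $x'^*=0$ and $x^*=0$ support its cone, and each contains at least two inversions. So each contains two vertices of the flattening. These four vertices are distinct, because $\pm\varepsilon\notin N$. But $\varepsilon$ lies in both planes, which contradicts the linear independence of vertices. ∎

### 6.2. Some inversion has full support

Let $\theta$ be minimal for the set of all vertices. We first prove:

**(★)** There are exactly two removable vertices, $\sigma$ and $x$. The complement of $\sigma$ is full, $q(\theta-x)=q(x)$, and $\theta$ is orthogonal to all vertices other than $\sigma,x$.

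**Case A: for some removable $x$, the complement $F$ of $x$ is exceptional.**

Then $\theta=\gamma+x$, and $q(x)\ge q(\gamma)$ by Lemma 6.1(a).

We may assume that $x$ is not joined to $\sigma$. Indeed, if it is, then $\theta-\tau\in N$ by (J). By Lemma 6.1(b), $F\setminus\{\tau\}$ is then not exceptional, so (E5) lets us exchange $\sigma$ and $\tau$.

Now (J) gives $\theta-\sigma\in N$. So the complement $F'$ of $\sigma$ is full or exceptional.

Suppose $F'$ is exceptional. Lemma 6.1(a) gives
$$q(\sigma)\ge q(\gamma_{F'})\ge q(x)\ge q(\gamma)\ge q(\sigma).$$
So $F$ has type II. Since $\gamma_{F'}=\theta-\sigma$, the face $F'$ has type II with the same arm, and $x$ is joined to $x_{j+1}$. Apply (J) to the decomposition
$$\gamma=(\sigma+x_{j+1}+\dots+x_r)+(x_1+\dots+x_r).$$
Then $x$ can be added to one of the two summands, and either result contradicts (M).

So $F'$ is full. Since $q(x)\geq 2q(x_r)$, it is a path with one multiple edge, and $x$ is joined to $x_1$ or $x_r$.

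Suppose $x$ is joined to $x_r\ne x_1$. Then $q$ is constant on the $x_i$, so $F$ has type I and is symmetric in $\sigma,\tau$. By the same argument the complement of $\tau$ is a full path, which forces $r=2$. Then $2\sigma+2x_2+x$ and $2\tau+2x_2+x$ lie in $N$. So does their average $\theta+x_2$, because $(\theta,x_2)<0$. This contradicts (R3).

Thus $x$ is joined to $x_1$. If $q(x)>q(\gamma)$, then $q(x)\ge4q(x_r)$ by (R2), which is impossible in finite type. So $q(x)=q(\gamma)$, and (★) follows from (E1).

**Case B: the complement of every removable vertex is full.**

Every defect then contains every removable vertex. So there are exactly two removable vertices $i,j$, and they form the only defect. Assume $q(i)\ge q(j)$. Let $H$ be the set of other vertices, and put $Y=\theta-i-j$. If $H=\emptyset$, then $N$ is a fake triple and (★) holds. Otherwise $i,j$ are leaves that are not joined, and $(i,j)\ge q(i)/2$.

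Let $\mathcal M$ be the set of $\mu\in N$ that involve $i$ and satisfy $\theta-\mu\in N$. By minimality, no such $\mu$ involves $j$. So each plane through $\theta$ contains at most one of them, and Lemma 3.1 gives $|\mathcal M|\le h(\theta)-1$.

By (J) and minimality, $\mathcal M$ is closed under removing vertices other than $i$. Hence it contains the whole interval from $i$ to $\theta-j$ in the root poset of the finite system $H\cup\{i\}$. This interval has an element of each height $1,\dots,h(\theta)-1$. It is therefore a chain. The same holds for $j$, and the two chains add the same vertices in opposite orders.

The first chain contains the sum over every connected subset of $H\cup\{i\}$ containing $i$. So $H\cup\{i\}$ is a path $i,z_1,\dots,z_r$. Likewise, $j$ is joined to $z_1$ or $z_r$. By (R3),
$$2i+Y\ \text{ and }\ 2j+Y\ \text{ are not both in }N.\tag{3}$$

*Suppose $Y=z_1+\dots+z_r$.* Then $j$ is joined to $z_r$. If $q(z_1)>q(i)$, then $q(Y)=q(z_1)$, and (R2) contradicts (3). So $q(z_1)\le q(i)$, and hence $(i,Y+j)\ge0$. By (R2), $q(i)=q(Y+j)$, which is the minimum of $q$ on $H\cup\{j\}$. Thus $q(i)=q(j)=q(z_1)$. So $q$ is constant on all vertices, and (★) holds.

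*Suppose $Y$ has a coefficient at least two.* Then the chain passes from $i+z_1+\dots+z_r$ to this sum plus $z$, where $z$ is the shorter end of the multiple edge. The sum from $i$ through that edge, plus $z$, is also in the chain. So the multiple edge is the final edge of the path $H\cup\{i\}$. The same holds for $H\cup\{j\}$.

- *Let $r=1$.* By (3), $Y\ne3z_1$, so $Y=2z_1$. Normalize $q(z_1)=1$. If $q(i)=3$, then (R2) applied to $i+(j+2z_1)$ gives $q(j)=3$ and $q(\theta)=1$. Then $(\theta,z_1)=-1$, which contradicts (R1). So $q(i)=q(j)=2$, and (★) holds.
- *Let $r\ge2$, with $j$ joined to $z_r$.* Then $r=2$. One chain begins by adding long, short, short. The other adds exactly short, long, short. These are not reverses of each other, so this case does not occur.
- *Let $r\ge2$, with $j$ joined to $z_1$.* Then both chains end by adding $z_1$. If $z_r$ is long, this contradicts (3). So $z_r$ is short, $Y=2(z_1+\dots+z_r)$, and (★) holds.

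**Conclusion from (★).** We have $(\theta,x)=(\theta,\sigma)=q(\theta)/2$.

We claim that $\sigma\in\{\lambda,\varphi\}$. Suppose not. Every defect contains $\sigma$, so there are two defects, and we are in Case A. By (I), $r_\sigma\theta\in N$, so $q(\theta)\le q(\sigma)$. But
$$q(\theta)\ge q(x)=q(\gamma)\ge q(\sigma),$$
so equality holds throughout. Thus $F$ has type II with $\kappa=1$, and $(\sigma,x)=0$. This leaves only one defect, a contradiction.

After inverting $w$ if necessary, $\sigma=\lambda$. Its complement is full, so $u=u_J$. No $\theta+z$ with $z$ a vertex other than $\sigma$ is a root of the dual algebra:

- For $z\ne x$, we have $(\theta,z)=0$, so $\theta-z$ would also be a root, and would lie in $N$.
- For $z=x$, the extreme elements $x$ and $\theta-x$ of the plane have equal length, so the plane contains only three inversions.

Thus $u\theta$ has $\alpha_s^\vee$-coefficient one, and no simple coroot of $J$ can be subtracted from it. Hence $u\theta=\alpha_s^\vee$. So $\theta=\theta_\lambda$, and Lemma 5.3 applies.

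### 6.3. No inversion has full support

We derive a contradiction. Every support is now full or exceptional. Let $\pi$ be the path in $\Gamma$ from $\lambda$ to $\varphi$. It lies in the support of every element of $R$. Let $Z$ be the set of vertices other than $\lambda,\varphi$ that are orthogonal to $R$, and put $Q=Z\cup\{\lambda,\varphi\}$.

**Step 1.** *If $Z\ne\emptyset$, there is a unique $\{\lambda,\varphi\}$-minimal inversion, and its support is $Q$. In any case, every vertex occurs in an element of $R$.*

By (I), a vertex outside $Z$ occurs in an element of $R$. Also by (I), $R^\perp$ is stable under reflections not involving $\lambda,\varphi$. So no vertex of $Z$ is joined to a vertex outside $Q$.

Let $z\in Z$, and let $\nu$ be $\{\lambda,z\}$-minimal. If $\nu$ were in $R$, then both $\nu$ and $\nu-z$ would be orthogonal to $z$, which is impossible. So $\nu\in N_+$. As $\lambda$ is a leaf of its support, $\nu$ is supported in $Z\cup\{\lambda\}$. The same argument applies to $\varphi$.

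Each component of $Z$ is therefore joined to both $\lambda$ and $\varphi$. So $Z$ is connected and contains the interior of $\pi$. A $\{\lambda,\varphi\}$-minimal inversion has $\lambda$ and $\varphi$ as leaves, so it is supported in $Q$.

Hence $\lambda$ and $\varphi$ are universal last and first vertices of $w_Q$. Factor $w_Q=aykb$ accordingly. Then $|S(k)|=|Q|-2$, and $S(y)$ is orthogonal to $S(k)$. The diagram of $w_Q$ is connected, so $y$ is a single letter. Thus exactly one element of $R$ is supported in $Q$.

By Proposition 5.2, $w_Q$ is a block. So it has an inversion with support $Q$, which must be that element.

**Step 2.** *The path $\pi$ contains a defect.*

Suppose not. Take a defect $\{x,\lambda\}$ and an element of $R$ involving $x$. This element is $\gamma_F$ for an exceptional face $F$. In a fake triple $\gamma_F=\mu+\nu$, neither $r_\mu\gamma_F$ nor $r_\nu\gamma_F$ lies in $N$. So by (I), each summand involves $\lambda$ or $\varphi$.

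If $\kappa>1$, this forces $\{\lambda,\varphi\}=\{\sigma,\tau\}$, which is a defect.

If $\kappa=1$ and $F$ has type I, let $\{\sigma,x_i\}$ be its defect. Then one of $\lambda,\varphi$ is $\sigma$, and the other lies in $\{x_1,\dots,x_i\}$. Again $\pi$ contains a defect.

So $F$ has type II, $\kappa=1$, and $\{x,\lambda\}=\{\sigma,x_j\}$. The fake triple of (E3) now shows that $\varphi$ lies in the arm, since otherwise $\pi$ would contain $\sigma$ and $x_j$. The arm together with $\lambda$ is a full face of type $B$. Let $z$ be the neighbour of $\varphi$ on $\pi$. Then
$$\psi=(\lambda+\dots+z)+2(\varphi+\dots+x_r)\in R.$$

Apply the same reasoning to a defect $\{x',\varphi\}$. It shows that $x'$ is joined to $z$, and that $(\varphi,x')=-(z,x')>0$. The vertex $x'$ lies outside the full face $\operatorname{supp}\psi$, and is joined to no other vertex of it. So $(\psi,x')>0$. Then $r_{x'}\psi$ has a negative coefficient, which contradicts (I).

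**Step 3.** By Step 2, every element of $R$ is $\gamma_F$ for an exceptional face $F$. The leaf $\sigma$ of $F$ lies on $\pi$, so it is $\lambda$ or $\varphi$.

By (E1), the interior of $\pi$ lies in $Z$. So there is a unique $\{\lambda,\varphi\}$-minimal inversion $\theta$. This follows from Step 1 if $Z\neq\emptyset$, and otherwise $\theta=\lambda+\varphi$. Its support $Q$ is exceptional, with ends $\lambda$ and $\varphi$.

Consider $\theta_\lambda=\gamma_F$. If $\lambda$ is an end of $F$, then Lemma 5.3 applies. In that case $w$ is a block, and so has an inversion of full support, contrary to assumption.

Hence $\sigma=\varphi$ and $\lambda=x_i$ with $i\ge2$. In type II, $i\le j$ by Step 2. The list in §5 shows that $\theta=\gamma_F-x_1-\dots-x_{i-1}$. Thus $\theta+x_{i-1}\in N$, where $x_{i-1}\notin Q$ is joined to $\lambda$.

The same argument for $w^{-1}$ gives such a vertex joined to $\varphi$. This contradicts Lemma 6.1(b) for $Q$, and completes the proof of Theorem 5.1. ∎

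## 7. Proofs of the main results

**Theorem A.** Lemma 2.2 gives (1)⇒(2). Proposition 4.2 and Theorem 5.1 give (2)⇒(3), by induction on $|S(w)|$.

Assume (3). Then $w=(pu_K)(u_Kb)$ is a BP decomposition with respect to $S(b)$. Its base is isomorphic to $X^K(p)$, which is smooth by Lemma 2.1 and (S3). Its fibre is smooth by induction. This proves (1) and the final assertion. ∎

**Corollary B.** There are finitely many blocks, and the recursion in (3) has at most $|S|$ steps. This proves finiteness.

If $vu_J$ is a block, then $X^J(v)$ is smooth. Conversely, suppose $X^J(v)$ is smooth, and write $vu_J=pb$ as in (3). Suppose $b\ne e$. Since $S$ is connected, some letter of $S(p)\setminus S(b)$ is adjacent to $S(b)$. By (D) this letter is not a right descent of $vu_J$, so it is $s$. Then $S(v)\subset S(p)$. So $S(p)=S$, which forces $b=e$, a contradiction. ∎

**Corollary C.** Let $p=cs_0u_J$ be exceptional. Its only right non-descent is $s_0$. Its left non-descents are the $s_i$ with $\langle cs_0\omega_{s_0},\alpha_i^\vee\rangle>0$. These are exactly the $s_i$ for which $\{\sigma,x_{i+1}\}$ is a defect. By (E4), an exceptional block with two left non-descents exists exactly when $G$ is wild.

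Suppose $G$ is wild, and let $w$ be the inverse of such a block. Then $X(w)$ is smooth. Since $w$ is primitive, a Grassmannian BP decomposition would force all but one of its letters to be right descents. So none exists.

Suppose $G$ is tame. Represent the given variety by $w$ with $J\subset D_R(w)$, so that $X(w)$ is smooth. Write $w=pb$ as in (3), and put $I=S(p)$. By (D), the set $K'=K\cup(J\setminus S(b))$ lies in $D_R(p)$, and $J\setminus S(b)$ commutes with $S(b)$.

If $K'=I$, then connectedness of $I$ gives $K=\emptyset$. So $X^J(w)\cong X^{J\cap S(b)}(b)$, and we use induction on length.

Otherwise, choose $L$ with $K'\subset L\subset D_R(p)$ and $|I\setminus L|=1$. Then $w=(pu_L)(u_Lb)$ is a Grassmannian BP decomposition with respect to $L\cup S(b)\supset J$. By (S3), $X^J(w)$ is a bundle over a smooth Schubert variety of Picard rank one, with smooth fibre $X^J(u_Lb)$. Induction and the associativity of BP decompositions [RS16, Lemma 4.3] give the tower. ∎

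For example, in type $A_4^{(2)}$ the element $s_2s_1s_2s_1s_0s_1s_2$ is smooth and has no Grassmannian BP decomposition. The Weyl group here is $\widetilde C_2$, where Gaetz and Gao found their rationally smooth counterexample.

**Corollary D.** By [RS17, Theorem 5.1], $\Lambda$ is a bijection from staircase diagrams labelled by maximal or nearly-maximal elements to elements with a complete BP decomposition. By the proof of Corollary C with $J=\emptyset$, every smooth element has such a decomposition.

By [RS17, Corollary 3.9], the steps of a labelled diagram give successive BP decompositions. So by (S3), its image is smooth exactly when all its labels are smooth. By Corollary B, the smooth labels are blocks. Conversely, every block of a tame group is maximal or nearly-maximal, because it is primitive and has at most one right non-descent.

A symmetric Cartan matrix has no exceptional blocks, so in that case only the maximal labelling occurs. ∎
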